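# Random codes are optimal to the constant term on Gaussian and other continuous-output channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best known achievability and converse bounds for channel coding differ by a constant factor. For the Gaussian channel this gap goes back to Shannon's paper of 1959. We close it with a new converse. At every rate between the critical rate and capacity, the optimal error probability is asymptotic to that of a random code. At fixed error probability, the optimal log code size lies exactly γ + o(1) nats below Shannon's cone-packing bound, where γ is Euler's constant. This determines the constant term of the normal approximation. The same gap γ, measured from the minimax meta-converse, holds for every finite constellation in Gaussian noise and for a general class of continuous-output channels.

## 1. The problem and the results

Logarithms are natural. We write φ, Φ and Q = 1 − Φ for the standard normal density, distribution function and tail. Let $P_e^*(n,M)$ be the least average error probability of a code with $M$ words of length $n$. Let $M^*(n,\epsilon)$ be the largest $M$ with $P_e^*\le\epsilon$.

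Erseghe [1] evaluates the meta-converse and the random-coding union bound of Polyanskiy, Poor and Verdú [2] to high order. The two bounds do not meet, so no such evaluation can locate the true limit between them.

### Previous results

* For the Gaussian channel between the critical rate and capacity, Shannon [3] determined $P_e^*$ up to a bounded factor. Later refinements [1, 4] retain such a factor.
* At fixed ε, $\log M^*=nC-\sqrt{nV}Q^{-1}(\epsilon)+\frac12\log n+O(1)$ for this channel [2, 5]. Yavas, Kostina and Effros [6] found the coefficient of $Q^{-1}(\epsilon)^2$ in the $O(1)$ term. Their bounds on the remaining constant do not match.
* For regular discrete memoryless channels, Moulin [7] bounded the constant term with a gap of one nat for weakly symmetric channels, and typically a few nats otherwise.
* Exact asymptotics of *random* codes are known; see Honda [8]. The missing ingredient has been a matching converse.

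The recent proofs of the weak simplex conjecture [9] and the spherical cap conjecture [10] identify the optimal equal-energy codes when $M\le n+1$. Here $M$ is exponential in $n$.

### New results

Call a sequence $\epsilon_n\in(0,1)$ *moderate* if $\log(1/\epsilon_n)=o(n)$ and $\limsup\epsilon_n<1$. Every fixed ε is moderate.

The Gaussian channel is $Y=x+Z$, with $Z\sim N(0,I_n)$ and $|x|^2\le nP$. Its capacity and dispersion are
$$C=\tfrac12\log(1+P),\qquad V=\frac{P(P+2)}{2(1+P)^2}.$$
Let $P_{\rm rc}(n,M)$ be the expected maximum-likelihood error probability of $M$ independent uniform words on the shell $|x|^2=nP$. Let $M_{\rm rc}(n,\epsilon)$ be the largest $M$ with $P_{\rm rc}\le\epsilon$.

Shannon's cone-packing bound $P_{\rm sp}(n,M)$ is the probability that $Y$ leaves the circular cone of normalized solid angle $1/M$ around a transmitted shell word. Let $M_{\rm sp}(n,\epsilon)$ be the real solution of $P_{\rm sp}=\epsilon$.

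**Theorem 1.** Fix $P>0$.

(a) Suppose $\frac1n\log M\to R$, with $R$ strictly between the critical rate and $C$. Let $-\rho\in(-1,0)$ be the slope of the reliability function at $R$. Then
$$P_e^*(n,M)\sim P_{\rm rc}(n,M)\sim\Gamma(1-\rho)\,P_{\rm sp}(n,M).$$

(b) For every moderate sequence,
$$\log M^*(n,\epsilon_n)=\log M_{\rm rc}(n,\epsilon_n)+o(1)=\log M_{\rm sp}(n,\epsilon_n)-\gamma+o(1).$$

(c) For fixed ε and $z=Q^{-1}(\epsilon)$,
$$\begin{aligned}\log M^*(n,\epsilon)={}&nC-\sqrt{nV}\,z+\tfrac12\log n+\frac{P^3+4P^2+6P+6}{6(1+P)^2(2+P)}\,z^2\\&+\frac{P(5P+9)}{6(1+P)(2+P)}+\frac12\log\frac{2\pi P}{(1+P)^2}-\gamma+o(1).\end{aligned}$$

Next consider a memoryless channel with a finite input alphabet and output densities $W(\cdot|a)$ on $\mathbb R^d$. An additive cost constraint on each codeword is allowed. Assume that the capacity $C$ is positive and that

> **(H)** near some point $y_*$ all the densities are positive and $C^1$, and the vectors $\nabla\log W(y_*|a)$ are pairwise distinct.

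Every finite constellation in Gaussian noise satisfies (H).

For a distribution μ on admissible words, let $X\sim\mu$ be the input and $Y$ the output, and put
$$S_\mu(v)=\max\Big\{\mathbb E\,\chi(X,Y):\ 0\le\chi\le1,\ \int\chi(x,y)\,\mu(dx)\le v\text{ for all }y\Big\}.$$
Define $M_{\rm mc}(n,\epsilon)$ by $\max_\mu S_\mu(1/M_{\rm mc})=1-\epsilon$. This is the minimax meta-converse in its linear-programming form [11, 12]. For these channels, define $P_{\rm rc}$ and $M_{\rm rc}$ using independent codewords drawn from the best μ.

**Theorem 2.** Under (H), for every moderate sequence,
$$\log M^*(n,\epsilon_n)=\log M_{\rm rc}(n,\epsilon_n)+o(1)=\log M_{\rm mc}(n,\epsilon_n)-\gamma+o(1).$$

Sphere-packing bounds allow the likelihood regions of the codewords to tile the output space. We show that they can cover no more of it than independently placed regions. On the sphere, with normalized measure, this reads as follows.

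**Theorem 3.** For all $\eta>0$ and $L\ge1$ there are $n_0$ and $v_0>0$ with the following property. Let $n\ge n_0$. Take finitely many caps in $S^{n-1}$, each of measure at most $v_0$, whose angular radii satisfy $\tan\alpha_m\le L\tan\alpha_{m'}$ for all $m,m'$. If their measures sum to λ, their union has measure at most $1-e^{-\lambda}+\eta$.

Hoehner and Kur [13] obtained the value $1-1/e$ at $\lambda=1$ for antipodal families of subexponentially many congruent caps. Theorem 3 has neither restriction.

**Method.** We perturb the output slightly without changing its law. Conditionally, the regions become remote Gaussian half-spaces, to which a correlation inequality applies. The motivation is the fact that particle systems invariant under independent motions tend to be mixed Poisson [14, 15]. We do not use those theorems.

Throughout, $c$ denotes a positive constant independent of $n$. It may depend on fixed tolerances and change from line to line.

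## 2. A Gaussian inequality

The next lemma is an approximate one-sided Šidák inequality. Related barycenter and tilting arguments appear in [9, 16, 17]. We give a direct proof.

**Lemma 1.** For each $\zeta>0$ there is $\tau_0$ such that the following holds in every dimension. If $G$ is standard Gaussian, $v_1,\dots,v_N$ are unit vectors, and all $\tau_i\ge\tau_0$, then
$$\mathbb P\big(\langle v_i,G\rangle\le\tau_i\text{ for all }i\big)\ge\exp\Big(-(1+\zeta)\sum_iQ(\tau_i)\Big).$$

*Proof.* Put $a(t)=(1+\zeta)\varphi(t)$. The density
$$q_t(s)=\frac{\varphi(s-a(t))}{\Phi(t-a(t))},\qquad s\le t,$$
has mean $a(t)-q_t(t)$. Since $q_t(t)/\varphi(t)\to1$ as $t\to\infty$, we can choose $\tau_0>0$ with $q_t(t)<a(t)$ for $t\ge\tau_0$. For such $t$ the mean is positive.

Let $K(t)=\{x:\langle v_i,x\rangle\le t_i\text{ for all }i\}$ and
$$F(t)=\log\mathbb P(G\in K(t))+(1+\zeta)\sum_iQ(t_i).$$
This function is continuous on the compact box $\prod_i[\tau_i,\infty]$ and vanishes at $(\infty,\dots,\infty)$. It suffices to show that a minimizer has no finite coordinate. Suppose a minimizer $t$ has one. Put $K=K(t)$ and $b=\mathbb E[G\mid G\in K]$.

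Some $i$ with $t_i<\infty$ satisfies $\langle v_i,b\rangle\le0$. Otherwise $b\neq0$, and every line parallel to $b$ meets $K$ in a half-line pointing in direction $-b$. That gives $|b|^2=\mathbb E[\langle G,b\rangle\mid G\in K]\le0$, a contradiction.

Fix this $i$. Let $g(s)$ be the probability that the other constraints hold, given $\langle v_i,G\rangle=s$. It is positive near $0$. It is log-concave, because marginals of log-concave functions are log-concave (Prékopa's theorem). Given $G\in K$, the variable $\langle v_i,G\rangle$ has density $f=\varphi g/\mathbb P(G\in K)$ on $(-\infty,t_i]$, and its mean is at most $0$.

The right derivative of $\log\mathbb P(G\in K(t))$ in $t_i$ is $\varphi(t_i)g(t_i+)/\mathbb P(G\in K)$. We claim that it is at most $q(t_i)$, where $q=q_{t_i}$. This is clear if $g(t_i+)=0$. Otherwise $g$ is continuous at $t_i$, and the derivative equals $f(t_i)$.

Suppose $f(t_i)>q(t_i)$. Since $f/q$ is log-concave, $\{f>q\}$ is an interval with right endpoint $t_i$. Its left endpoint $s_0$ is finite, because both densities integrate to one. Then $\int(s-s_0)(f-q)\,ds\ge0$, so $f$ has positive mean. This contradiction proves the claim.

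Thus $\partial_i^+F(t)\le q(t_i)-a(t_i)<0$, contradicting minimality. ∎

## 3. Proof of Theorem 3

Let $\omega(h)$ be the measure of $\{w\in S^{n-1}:w_1>h\}$. The density $f=-\omega'$ is proportional to $(1-h^2)^{(n-3)/2}$, so ω is log-concave. For $0<h<1$,
$$\omega(h)\le\frac{(1-h^2)f(h)}{(n-1)h}\le\Big(1+\frac1{(n-1)h^2}\Big)\omega(h).\tag{1}$$
Indeed, the middle expression vanishes at $1$ and has derivative $-f(h)\big(1+\frac{1-h^2}{(n-1)h^2}\big)$.

Put $\Delta=(1-h^2)/(nh)$. When $nh^2\to\infty$, we have $\Delta=o(h)$, $\Delta=o(1-h)$ and $f(h)/\omega(h)\sim1/\Delta$. With log-concavity this gives
$$\frac{\omega(h+u\Delta)}{\omega(h)}=e^{-u}+o(1)\ \ (u\text{ bounded}),\qquad\frac{\omega(h-u\Delta)}{\omega(h)}\le e^{2u}\ \ (u\ge0).\tag{2}$$

It suffices to treat a sequence of families with $n\to\infty$, largest cap measure tending to $0$, and $\lambda\le\log(1/\eta)$. Let the caps have centers $u_m$ and heights $h_m=\cos\alpha_m$, with corresponding $\Delta_m$. Then $\min_m nh_m^2\to\infty$.

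Fix a small ζ and then a large $A$. Set
$$\kappa=\frac An\max_m\tan\alpha_m,\qquad A_m=\frac{n\kappa}{\tan\alpha_m}\in[A,LA].$$
Then
$$\kappa\sqrt{1-h_m^2}=A_m\Delta_m,\qquad n\kappa^2h_m=A_m^2\Delta_m,\qquad n\kappa^2\to0.$$

Let $U$ be uniform on the sphere, and let $G$ be standard Gaussian in $U^\perp$. Put
$$\hat r=\sqrt{1+\kappa^2|G|^2},\qquad Y=\frac{U+\kappa G}{\hat r},\qquad r=\sqrt{1+\kappa^2(n-n^{2/3})}.$$
By rotational invariance, $Y$ is uniform and independent of $\hat r$. Also $\mathbb P(\hat r<r)\to0$. Define
$$B_m=\{\langle u_m,U+\kappa G\rangle>h_mr\}.$$
If $\hat r\ge r$ and $Y$ lies in cap $m$, then $B_m$ occurs.

**The events $B_m$ are hardly larger than the caps.** We have $\mathbb P(B_m)=\mathbb E\,\omega(h_mr/\hat r)$ and
$$h_m-h_mr/\hat r\le A_m^2\Delta_mD,\qquad D=\frac{(|G|^2-n+n^{2/3})^+}{n}.$$
Since $\mathbb Ee^{2L^2A^2D}\to1$, (2) gives $\sum_m\mathbb P(B_m)\le\lambda+o(1)$.

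**Given $U$, they are usually remote half-spaces.** Put $s_m=h_m+A_m^2\Delta_m/4$. By (2), outside an event of probability at most $\lambda e^{-A^2/4}+o(1)$, we have $\langle u_m,U\rangle\le s_m$ for every $m$.

Given $U$ with $\langle u_m,U\rangle=s$, the event $B_m$ is a half-space for $G$ with normalized threshold
$$\frac{h_mr-s}{\kappa\sqrt{1-s^2}}.$$
Here $h_mr=h_m+(A_m^2/2+o(1))\Delta_m<1$. The threshold therefore decreases in $s$, and at $s=s_m$ it equals $A_m/4+o(1)$.

For large $A$ we can apply Lemma 1 conditionally on $U$, and then Jensen's inequality. The result is
$$\mathbb P(Y\text{ is uncovered})\ge e^{-(1+\zeta)\lambda}-\lambda e^{-A^2/4}-o(1).$$
Taking ζ small and $A$ large proves the theorem. ∎

## 4. From coverage to codes

We express codes, random codes and the meta-converse through one function; compare [18, 19]. Put
$$\ell_x(y)=\log W^n(y|x),\qquad d\nu=e^t\,dt\,dy,\qquad\Lambda_\mu(y,t)=\mu\{x:\ell_x(y)>t\}.$$
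For each $x$, the measure $\mathbf 1\{\ell_x(y)>t\}\,d\nu$ is the law of $(Y,\ell_x(Y)-\mathcal E)$. Here $Y$ is the output for input $x$, and $\mathcal E$ is an independent unit exponential variable. It follows that
$$p_\mu(s)=e^s\,\nu\{\Lambda_\mu>e^s\}$$
is a probability density, and that $p_\mu\le1$. For Lipschitz Ψ with $\Psi(0)=0$, Fubini's theorem gives
$$J_\mu(\Psi):=\frac1M\int\Psi(M\Lambda_\mu)\,d\nu=\int_{\mathbb R}\Psi'(e^u)\,p_\mu(u-\log M)\,du.\tag{3}$$

Maximizing separately for each $y$ in the definition of $S_\mu$ gives
$$S_\mu(v)=\int\min(v,\Lambda_\mu)\,d\nu=\int_{-\infty}^{\log v}p_\mu(s)\,ds.\tag{4}$$
In particular, $S_\mu(v)$ is jointly concave in $(\mu,v)$.

The maximum-likelihood success probability of a code $x_1,\dots,x_M$ is
$$P_c=\frac1M\,\nu\{(y,t):\ell_{x_m}(y)>t\text{ for some }m\}.\tag{5}$$

For $0\le\eta<1/e$, define the concave function
$$\Psi_\eta(\lambda)=\min(\lambda,\,1,\,1-e^{-\lambda}+\eta).$$
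Then $\Psi_0(\lambda)=1-e^{-\lambda}$, and $|\Psi_\eta'(e^u)-\mathbf 1\{u<0\}|\le e^{-|u|}$. For independent words with law μ, (5) gives
$$\mathbb EP_c=\frac1M\int\big(1-(1-\Lambda_\mu)^M\big)\,d\nu\ge J_\mu(\Psi_0).\tag{6}$$
Our converses will bound the success probability of every code by $J_\mu(\Psi_\eta)$, for a suitable μ and up to a negligible error.

Call a family of input distributions *flat* if for every $\theta>0$ there is $c>0$ such that, for large $n$ and all its members of length $n$,
$$p_\mu(s)\le e^\theta p_\mu(s')+e^{-cn}\qquad\text{whenever }|s-s'|\le1.$$

**Lemma 2.** For a flat family and any $\xi>0$, there are $\eta,c>0$ such that, for large $n$, all members μ and all $M$,
$$S_\mu(e^{-\gamma-\xi}/M)-e^{-cn}\le J_\mu(\Psi_0)\le J_\mu(\Psi_\eta)\le S_\mu(e^{-\gamma+\xi}/M)+e^{-cn}.$$

*Proof.* We use the classical identity
$$\int_0^\infty\big(e^{-\lambda}-\mathbf 1\{\lambda<1\}\big)\frac{d\lambda}{\lambda}=-\gamma.$$
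Put $D(u)=\Psi_\eta'(e^u)-\mathbf 1\{u<-\gamma+\xi\}$. By dominated convergence, $\int D\to-\xi$ as $\eta\to0$. Fix η with $\int D<0$. Since $D(u)=O(e^{-|u|})$, we can then fix θ with
$$\int D+\int|D(u)|\big(e^{\theta(1+|u|)}-1\big)\,du<0.$$
By flatness, $\tilde p=p_\mu+e^{-cn}/(e^\theta-1)$ satisfies $\tilde p(s)\le e^\theta\tilde p(s')$ for $|s-s'|\le1$. Hence
$$|\log\tilde p(s+u)-\log\tilde p(s)|\le\theta(1+|u|),$$
and so $\int D(u)\tilde p(u-\log M)\,du<0$. By (3) and (4), this proves the last inequality of the lemma.

The first inequality follows in the same way from $D(u)=\mathbf 1\{u<-\gamma-\xi\}-\Psi_0'(e^u)$. The middle one holds because $\Psi_0\le\Psi_\eta$. ∎

**Lemma 3.** Let $S=S_n$ be continuous, concave and nondecreasing, with $S(0)=0$ and $S(1)=1$. Let $v(\epsilon)$ solve $S(v)=1-\epsilon$. Assume:

1. $\log v(\epsilon_n)=-nC+o(n)$ for every moderate sequence.
2. For every $\xi>0$ and every sequence $M=e^{nC+o(n)}$, for large $n$,
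$$S(e^{-\gamma-\xi}/M)-e^{-cn}\le1-P_{\rm rc}\le1-P_e^*\le S(e^{-\gamma+\xi}/M)+e^{-cn}.$$

Then, for moderate sequences, both $\log M^*$ and $\log M_{\rm rc}$ equal $-\log v(\epsilon_n)-\gamma+o(1)$.

*Proof.* Put $v=v(\epsilon_n)$ and $v'=v(\epsilon_n/2)=ve^{o(n)}$. By concavity,
$$S(e^\xi v)-S(v)\ge\frac{\epsilon_n}2\min\Big(1,\frac{(e^\xi-1)v}{v'}\Big)=e^{-o(n)}.$$
Also $S(v)-S(e^{-\xi}v)$ is at least $e^{-\xi}$ times the left side. Both differences therefore dominate $e^{-cn}$.

So $P_{\rm rc}<\epsilon_n$ at $M=\lfloor e^{-\gamma-2\xi}/v\rfloor$, and $P_e^*>\epsilon_n$ at $M=\lceil e^{-\gamma+2\xi}/v\rceil$. Since $P_e^*$ is nondecreasing in $M$ and ξ is arbitrary, the lemma follows. ∎

## 5. Proof of Theorem 1

### 5.1 The shell distribution

Let the subscript ∘ denote the uniform distribution on the shell, and write $p=p_\circ$. Integrating over $t$ gives
$$\nu\{\Lambda_\circ>\omega(h)\}=g(h):=e^{-nP/2}\,\mathbb Ee^{\sqrt{nP}\,h|Z|}.$$
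Thus $p(\log\omega(h))=\omega(h)g(h)$. The cosine $H$ of the angle between $x$ and $Y$ has density $fg$, with $f$ as in Section 3. So $1-S_\circ(1/M)=P_{\rm sp}(n,M)$.

By Laplace's method, for every real $h$,
$$\frac1n\log g(h)\to\psi(h)=\max_{r>0}\Big[\sqrt P\,hr+\log r-\frac{r^2-1+P}2\Big].$$
The maximizer is $r(h)=(\sqrt Ph+\sqrt{Ph^2+4})/2$. Since $\log g$ is convex, $\frac1n(\log g)'\to\sqrt P\,r(h)$ uniformly on $[-1,1]$. By (1), at $s=\log\omega(h)$,
$$(\log p)'(s)=1-\frac{\omega(h)}{f(h)}(\log g)'(h)=-\rho(h)+o(1),\qquad\rho(h):=\frac{\sqrt P\,r(h)(1-h^2)}h-1.\tag{7}$$
This holds uniformly on $[h_0,1)$ for each $h_0>0$. If $h_0$ is small, then also $(\log p)'\le-1$ for all $h\le h_0$, because $\omega/f$ decreases and $r(h)\ge r(-1)>0$.

The function $\rho(h)$ decreases strictly from $\infty$ to $-1$ on $(0,1)$. The height $h$ corresponds to the rate $R=-\frac12\log(1-h^2)$, and $\rho(h)=0$ at $R=C$.

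Given θ, (7) provides $\beta>0$ with $|(\log p)'|\le\theta$ for $|s+nC|\le3\beta n$. For $|s+nC|\ge\beta n$, the density decays at a fixed exponential rate as $s$ moves away from $-nC$. Since $p\le1$, its values and its total mass on $|s+nC|\ge2\beta n$ are exponentially small. Hence **the shell distribution is flat**, and $S_\circ$ satisfies condition 1 of Lemma 3.

### 5.2 Codes on the shell

Suppose all words lie on the shell. For fixed $|y|$ and $t$, the sets in (5) are $M$ congruent caps of measure $\Lambda_\circ$. If $M\Lambda_\circ\le\log(1/\eta)$ we apply Theorem 3 and the union bound. Otherwise we bound the covered fraction by $1$. For large $n$ and $M$, this gives
$$P_c\le J_\circ(\Psi_\eta).\tag{8}$$

Now let $\frac1n\log M\to R<C$, and put $h=\sqrt{1-e^{-2R}}$ and $\rho=\rho(h)$. The exponent of $p(-\log M)$ is Shannon's sphere-packing exponent $E(R,P)=R-\psi(h)>0$. Its slope in $R$ is $-\rho$, and the critical rate is where $\rho=1$. It increases strictly in $P$, since $\partial\psi/\partial\sqrt P=hr(h)-\sqrt P<0$.

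Assume $0<\rho<1$. By (7),
$$\frac{p(u-\log M)}{p(-\log M)}\to e^{-\rho u}.$$
For any $\theta>0$ and large $n$, this ratio is at most $e^{-\rho u+\theta|u|}$ for all $u$. Dominated convergence in (3) and (4) yields
$$\frac{1-J_\circ(\Psi_\eta)}{P_{\rm sp}(n,M)}\to\rho\int\big(1-\Psi_\eta'(e^u)\big)e^{-\rho u}\,du.$$
The right side is continuous at $\eta=0$, where it equals
$$\rho\int_0^\infty(1-e^{-\lambda})\lambda^{-1-\rho}\,d\lambda=\Gamma(1-\rho).$$
With (6) and (8), this proves (a) for codes on the shell.

### 5.3 Part (a) for codes in the ball

Take an optimal code. Its error probability is $P_e\le P_{\rm rc}=e^{-nE(R,P)+o(n)}$. Fix $0<\delta<8E(R,P)$ so small that $R$ still lies strictly between the critical rate and capacity at power $P-\delta$.

Fewer than $M/n$ words have energy at most $n(P-\delta)$. Otherwise they form a subcode with error at most $nP_e$. Appending one coordinate puts this subcode on the shell of energy $(n+1)(P-\delta)$. That contradicts Section 5.2, because $E(R,P-\delta)<E(R,P)$.

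Only $o(M)$ words have another codeword within distance $\sqrt{n\delta}$. Indeed, with ties broken uniformly, each such word has error probability at least $Q(\sqrt{n\delta}/2)=e^{-n\delta/8+o(n)}$.

Delete both kinds of words. There remain $M'\sim M$ words, with error at most $(1+o(1))P_e$. Any two of them satisfy
$$2\langle x_m,x_j-x_m\rangle=|x_j|^2-|x_m|^2-|x_j-x_m|^2<0.$$
So translation by a positive multiple of $x_m$ maps the Voronoi cell of $x_m$ into itself. We may therefore scale every word up to the shell, keeping the decoder, without increasing the error. Since $P_{\rm sp}(n,M')\sim P_{\rm sp}(n,M)$, part (a) follows.

### 5.4 Part (b)

By (6) and Lemmas 2 and 3, it suffices to prove
$$P_c\le J_\circ(\Psi_\eta)+e^{-cn}\tag{9}$$
for codes in the ball with $M=e^{nC+o(n)}$. Fix a small $\delta>0$.

Let $q$ be the density of $N(0,(1+P)I_n)$, and put $b=nC-n\delta/(4+4P)$. If $|x|^2\le n(P-\delta)$, then
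$$\ell_x(Y)-\log q(Y)=nC-\frac{|Z|^2}2+\frac{|Y|^2}{2(1+P)}$$
exceeds $b$ with exponentially small probability. Since the decoding regions are disjoint, such words contribute at most $e^{-cn}+e^b/M$ to $P_c$. Replace them by shell words, at this exponentially small cost. All energies now lie in $[n(P-\delta),nP]$.

Let μ be the law of a uniformly chosen codeword after a uniform rotation. Write the condition $\ell_x(y)>t$ as $|y-x|^2<D$, where $D=D(t)$. Under the measure $\mathbf 1\{\ell_x>t\}\,d\nu$, we have $y=x+Z$ and $D=|Z|^2+2\mathcal E$. So for every word in this energy range, the region
$$\Omega=\big\{\,\big||y|^2/n-1-P\big|\le2\delta,\ \ |D/n-1|\le\delta\,\big\}$$
has probability at least $1-e^{-cn}$.

In Ω, the word $x$ cuts from the sphere of radius $|y|$ a cap of height
$$\frac{|x|^2+|y|^2-D}{2|x||y|}=\sqrt{\frac P{1+P}}+O(\delta).\tag{10}$$
Theorem 3 inside Ω and the union bound outside it give $P_c\le J_\mu(\Psi_\eta)+e^{-cn}$.

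Let $w(|y|,D)=\Psi_\eta'(M\Lambda_\circ)\in[0,1]$, using the right derivative. Let $\hat x_m$ be $x_m$ scaled to the shell. By concavity of $\Psi_\eta$,
$$J_\mu(\Psi_\eta)-J_\circ(\Psi_\eta)\le\int w\,(\Lambda_\mu-\Lambda_\circ)\,d\nu=\frac1M\sum_m\mathbb E\big[w(|x_m+Z|,D)-w(|\hat x_m+Z|,D)\big].$$
In Ω the height (10) increases with $|y|$, so $w$ is nondecreasing in $|y|$. Moreover, $|x_m+Z|\le|\hat x_m+Z|$ unless $\langle Z,x_m\rangle<-|x_m|^2$, an event of exponentially small probability. The last display is therefore at most $e^{-cn}$. This proves (9).

### 5.5 Part (c)

We have $M_{\rm sp}=1/\omega(h)$, where $h$ is the ε-quantile of $H$. Outside an exponentially unlikely event, $H>0$ and
$$\frac1{1-H^2}=1+Pe^{\Xi},\qquad\Xi=2\log\Big(1+\frac{Z_1}{\sqrt{nP}}\Big)-\log\frac{\chi^2_{n-1}}n,$$
where the two terms of Ξ are independent. Taylor expansion gives its first three formal cumulants, to leading order, as $k_1/n$, $k_2/n$ and $k_3/n^2$, with
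$$k_1=2-\frac1P,\qquad k_2=2+\frac4P,\qquad k_3=4-\frac{24}{P^2}.$$

The formal Edgeworth expansion is valid for a smooth function, with nonzero gradient, of the mean of i.i.d. vectors having a density and all moments [20]. This applies after writing $Z_1/\sqrt{n-1}$ as a mean of $n-1$ standard normals. Inverting the expansion gives the ε-quantile
$$\Xi_\epsilon=-z\sqrt{\frac{k_2}n}+\frac1n\Big(k_1+\frac{k_3}{6k_2}(z^2-1)\Big)+o(1/n).$$
Put $a=P/(1+P)$. By (1) and Stirling's formula,
$$\begin{aligned}\log M_{\rm sp}&=\frac{n-1}2\log(1+Pe^{\Xi_\epsilon})+\frac12\log(2\pi na)+o(1)\\&=(n-1)C+\frac{na}2\,\Xi_\epsilon+\frac{na(1-a)}4\,\Xi_\epsilon^2+\frac12\log(2\pi na)+o(1).\end{aligned}$$
Substituting $\Xi_\epsilon$ and applying (b) gives (c). ∎

## 6. Proof of Theorem 2

Rotations are no longer available. Instead we exchange coordinates whose outputs are nearly equal. The exchanges are exact symmetries of the channel, and each changes every log-likelihood only slightly.

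### 6.1 Reduction

Call a word *degenerate* if one letter occupies more than a fraction $1-\beta$ of its positions. Fix $\beta>0$ so that, for large $n$, there are at most $e^{nC/2}$ degenerate words. The union of their sets $\{\ell_x>t\}$ has ν-measure at most $e^{nC/2}$.

Replace all degenerate words by an admissible nondegenerate word. By (4) and (5), this reduces $S_\mu(v)$ by at most $ve^{nC/2}$, and $P_c$ by at most $e^{nC/2}/M$. Both losses are exponentially small at rates tending to $C$.

Let $\mathcal P$ be the family of permutation-invariant distributions on admissible nondegenerate words. We will prove two statements.

* **(A)** The family $\mathcal P$ is flat.
* **(B)** For each $\eta>0$ and large $n$, every code of nondegenerate words satisfies $P_c\le J_\mu(\Psi_\eta)+e^{-cn}$. Here $\mu\in\mathcal P$ is the law of a uniformly chosen codeword after a uniform permutation.

These imply the theorem. The function $S=\max_\mu S_\mu$ is concave. By concavity in μ, averaging μ over permutations does not decrease $S_\mu$. So (A), (B), (6) and Lemma 2 give condition 2 of Lemma 3.

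Condition 1 is the standard estimate $\log M_{\rm mc}=nC+o(n)$. Its lower half follows from $M_{\rm mc}\ge M^*$ and positivity of the error exponent below capacity. Its upper half follows from the law of large numbers, using the product capacity-achieving output distribution in the meta-converse.

### 6.2 Random exchanges

We choose a large $T$, then a small δ, and finally let $n\to\infty$. Implied constants depend only on $W$ and β unless indicated.

By (H), there is a unit vector $e$ for which the numbers $g_a=\partial_e\log W(y_*|a)$ are distinct. Let $A$ and $B$ be the balls of radius $\delta^3$ centered at $y_*+\delta e$ and $y_*-\delta e$. Put $k=\lceil T/\delta^2\rceil$ and
$$d(a,b)=\frac12\log\frac{W(A|a)W(B|b)}{W(B|a)W(A|b)}=\delta(g_a-g_b)+o(\delta).$$

For a word $x$ with empirical distribution $q$, define the distribution $q_A(a)\propto q(a)W(A|a)$, and similarly $q_B$. Call $(x,y)$ *typical* if the following hold for $A$, and likewise for $B$:

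* at least $\sqrt n$ coordinates of $y$ lie in $A$;
* the empirical distribution of $x$ on those coordinates is within $1/(kT)$ of $q_A$ in total variation.

Split $\Lambda_\mu=\Lambda^{\rm ty}+\Lambda^{\rm at}$ according to whether $(x,y)$ is typical or atypical. By Hoeffding's inequality, the output is atypical with probability at most $e^{-cn}$, uniformly in the input. Therefore
$$\int\Lambda^{\rm at}\,d\nu\le e^{-cn}.\tag{11}$$

Fix $y$ with at least $\sqrt n$ coordinates in each ball. Choose uniformly at random distinct indices $i_1,\dots,i_k$ with outputs in $A$. Independently choose distinct $j_1,\dots,j_k$ with outputs in $B$. For a word $x$, set
$$a_r=\frac12\log\frac{W(y_{i_r}|x_{i_r})W(y_{j_r}|x_{j_r})}{W(y_{j_r}|x_{i_r})W(y_{i_r}|x_{j_r})}=d(x_{i_r},x_{j_r})+O(\delta^3),$$
$$\sigma^2=\sum_ra_r^2=O(T),\qquad\ell^0=\ell_x(y)-\sum_ra_r.$$
Exchanging the letters in positions $i_r$ and $j_r$ changes the sign of $a_r$. It preserves σ and $\ell^0$.

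Call $x$ *balanced* if
$$\sigma^2\ge c_1T\qquad\text{and}\qquad\Big|\sum_ra_r-\sigma^2\Big|\le T^{3/4}.$$

**Lemma 4.** There is $c_1=c_1(W,\beta)>0$ with the following property. If $x$ is nondegenerate and $(x,y)$ is typical, then $x$ is unbalanced with probability $O(T^{-1/2})$ over the choice of indices.

*Proof.* Up to total variation $2/T+o(1)$, the pairs $(x_{i_r},x_{j_r})$ are i.i.d. with law $q_A\otimes q_B$. Under this law, the probability of $(a,b)$ is $e^{2d(a,b)}$ times that of $(b,a)$. Hence
$$\mathbb Ed=\mathbb E[d\tanh d]=\mathbb Ed^2+O(\delta^4).$$
Nondegeneracy gives $\mathbb P(a\ne b)\ge\beta/2$, so $\mathbb Ed^2\asymp\delta^2$.

Write $d_r=d(x_{i_r},x_{j_r})$. Then $\sum d_r^2$ has mean of order $T$ and variance $O(T\delta^2)$. The sum $\sum(d_r-d_r^2)$ has mean $O(T\delta^2)$ and variance $O(T)$. Replacing $d_r$ by $a_r$ changes these sums by $O(T\delta)$. Chebyshev's inequality finishes the proof. ∎

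**Lemma 5.** Given $K,\theta>0$, take $T$ large, then δ small, then $n$ large. For all $\mu\in\mathcal P$, all $(y,t)$ and all $|u|\le K$,
$$\Lambda^{\rm ty}(y,t)\le e^{u+\theta}\Lambda_\mu(y,t+u).$$

*Proof.* If $y$ has too few coordinates in $A$ or $B$, the left side is zero. Otherwise draw $X\sim\mu$ independently of the indices, and write $\ell=\ell_X(y)$.

Let $\mathcal F$ record the indices, and $X$ up to the $k$ exchanges. Given $\mathcal F$, the variable $\ell-\ell^0$ is a sum of the numbers $\pm|a_r|$ with independent fair signs. If $\sigma^2\ge c_1T$, the Berry–Esseen theorem puts its distribution function within $O(\delta)$ of that of $N(0,\sigma^2)$.

Let $I$ be an interval of length one. By Lemma 4,
$$\mathbb P(\ell\in I,\text{ typical})\le\big(1+O(T^{-1/2})\big)\,\mathbb P(\ell\in I,\text{ balanced}).$$
Consider an atom of $\mathcal F$ that meets the event on the right. There $\sigma^2\asymp T$, and $|s-\sigma^2|\le T^{3/4}+1$ for every $s\in I-\ell^0$. The ratio of the $N(0,\sigma^2)$ density at $s$ to its value at $s+u$ is
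$$\exp\frac{2su+u^2}{2\sigma^2}=\exp\big(u+O_K(T^{-1/4})\big).$$
Both intervals $I-\ell^0$ and $I+u-\ell^0$ have Gaussian mass bounded below independently of δ. So for small δ, on this atom,
$$\mathbb P(\ell\in I\mid\mathcal F)\le e^{u+\theta/2}\,\mathbb P(\ell\in I+u\mid\mathcal F).$$
Sum over these atoms and over $I=(t+j,t+j+1]$, $j\ge0$. ∎

### 6.3 Proof of (A)

Suppose $\Lambda_\mu(y,t)>e^s$. By Lemma 5, either $\Lambda^{\rm at}(y,t)>(1-e^{-\theta})e^s$ or $\Lambda_\mu(y,t+u)>e^{s-u-2\theta}$. Markov's inequality, (11) and a shift of $t$ give
$$\nu\{\Lambda_\mu>e^s\}\le\frac{e^{-cn-s}}{1-e^{-\theta}}+e^{-u}\,\nu\{\Lambda_\mu>e^{s-u-2\theta}\}.$$
Equivalently,
$$p_\mu(s)\le e^{2\theta}p_\mu(s-u-2\theta)+\frac{e^{-cn}}{1-e^{-\theta}}.$$
Taking $K=2$ and θ arbitrarily small proves flatness.

### 6.4 Proof of (B)

Apply one uniform random permutation π to the whole code. This does not change $P_c$. Fix $(y,t)$, and put $\ell_m=\ell_{\pi x_m}(y)$ and $\lambda=M\Lambda_\mu(y,t)$. By (5), (11) and the union bound, it suffices to prove
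$$\mathbb P(\ell_m>t\text{ for some }m)\le1-e^{-\lambda}+\eta+M\Lambda^{\rm at}(y,t).\tag{12}$$
This is immediate if $\lambda>\log(1/\eta)$, or if $y$ has too few coordinates in $A$ or $B$. Assume neither holds. Put $\zeta=\eta/12$. We choose $K$ large, and then $T$, δ and $n$ as before.

Choose the indices independently of π. Let $\mathcal F$ record the indices, and π up to the $k$ exchanges. Given $\mathcal F$,
$$\ell_m=\ell_m^0+\sum_{r=1}^k\varepsilon_ra_{m,r}.$$
Here the $a_{m,r}=O(\delta)$ are fixed, and the independent fair signs $\varepsilon_r$ are shared by all $m$. Call $m$ *regular* if
$$\sigma_m^2\ge c_1T\qquad\text{and}\qquad|t-\ell_m^0-\sigma_m^2|\le T^{3/4}+K.$$
This property is $\mathcal F$-measurable.

**Irregular words.** Suppose $m$ is irregular and $\ell_m>t$. Then the word is atypical, or typical and unbalanced, or typical with $\ell_m>t+K$. Apply Lemma 4 to the second case. Apply Lemma 5, with $u=-K$ and $\theta=1$, to the third. The expected number of such $m$ is at most
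$$M\Lambda^{\rm at}+O(T^{-1/2})\lambda+e^{1-K}\lambda\le M\Lambda^{\rm at}+\eta/2.\tag{13}$$

**Regular words.** For regular $m$, the normalized threshold $\tau_m=(t-\ell_m^0)/\sigma_m$ is of order $\sqrt T$. For large $T$ it exceeds the $\tau_0$ of Lemma 1. Also $Q(\tau_m)$ is bounded below independently of δ. For small δ, the Berry–Esseen theorem therefore gives
$$Q(\tau_m)\le(1+\zeta)\,\mathbb P(\ell_m>t\mid\mathcal F).$$
Let $N=\sum_{m\text{ regular}}\mathbb P(\ell_m>t\mid\mathcal F)$, so that $\mathbb EN\le\lambda$. We claim that
$$\mathbb P(\ell_m\le t\text{ for all regular }m\mid\mathcal F)\ge e^{-(1+\zeta)^2N}-\eta/4.\tag{14}$$

This is trivial if $N>\log(4/\eta)$. Otherwise the number of regular indices is bounded independently of δ and $n$. The vector
$$\big((\ell_m-\ell_m^0)/\sigma_m\big)_{m\text{ regular}}$$
then has bounded dimension, unit variances, and independent centered summands of size $O(\delta)$.

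As $\delta\to0$, its distribution function is uniformly close to that of the Gaussian vector with the same covariance. Indeed, along any sequence of such vectors we may pass to a subsequence with fixed dimension and convergent covariance. Lindeberg's theorem then applies, and the limiting distribution function is continuous because its marginals are standard normal. Lemma 1 now gives (14).

By Jensen's inequality, the expectation of the right side of (14) is at least
$$e^{-(1+\zeta)^2\lambda}-\eta/4\ge e^{-\lambda}-\eta/2.$$
Together with (13), this proves (12), and hence Theorem 2. ∎

## 7. Scope

The results are asymptotic and concern average error probability. They do not cover discrete output alphabets, where an exchange cannot be made arbitrarily small. In particular, they leave open the constant term for the binary symmetric channel.

Some hypothesis on the channel is needed. On the $q$-ary erasure channel, suppose exactly $k$ symbols survive. A random linear code of dimension $k$ is then decoded with probability $1-O(1/q)$, whereas $q^k$ independent words give about $1-1/e$.
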